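\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\Com}{\mathbb{C}}
\newcommand{\hS}{\widehat{\Sigma}}
\newcommand{\bz}{{\bar z}}
\newcommand{\ind}{\mathop{\mathrm{ind}}\nolimits}
\newcommand{\Hi}{\langle\mathsf{H}\mathrm{1}\rangle}
\newcommand{\Hii}{\langle\mathsf{H}\mathrm{2}\rangle}
\newenvironment{Assumption}[1]
{\begin{description}\item[$#1$]\quad}
{\end{description}}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{ex}{Example}
\newenvironment{Example}{\begin{ex}}{\qed\end{ex}}
\begin{document}

\noindent
{\LARGE\textbf{Minimal surfaces of finite index\\[0.5ex] in higher codimension}}
\begin{quote}
{\small
We determine which minimal surfaces in~$\Real^n$ have finite Morse index,
for every~$n$, among those that are parabolic and of finite genus.
The index is finite if and only if the smallest algebraic bundle
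containing the Gauss map is isotropic and horizontal.
It then equals the index of an elliptic form on a closed surface,
even if the total curvature is infinite.
We also prove that every stable parabolic minimal surface of genus zero
is holomorphic, which removes the conditions on the ends
from theorems of Micallef and of Sagman and Thalmaier.
In~$\Real^4$ we can dispense with parabolicity:
a complete oriented minimal surface of finite genus
with countably many ends has finite index if and only if
it is holomorphic or has finite total curvature.
This dichotomy fails in~$\Real^5$.
}
\end{quote}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}
A complete oriented minimal surface in~$\Real^3$ has finite Morse index
exactly when its total curvature is finite.
This theorem of Fischer-Colbrie~\cite{FC} and Gulliver~\cite{Gu}
reduces the study of such surfaces to that of meromorphic functions
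on closed Riemann surfaces.
In~$\Real^n$, finite total curvature still implies finite index~\cite{Na,CT,EM}.
The converse is false for $n\geq4$, because holomorphic curves are stable
however large their curvature may be.
To our knowledge, no substitute for the converse has been found for any $n\geq4$.

Even the case of index zero is only partly understood.
Micallef~\cite{Mi} proved that a complete oriented stable minimal surface
is holomorphic if it is parabolic and $n=4$,
or if it has genus zero and finite total curvature and~$n$ is arbitrary.
The second statement fails in genus two~\cite{AMP}.
In genus one it holds provided all finite covers are stable~\cite{FS};
see~\cite{LW} for further holomorphicity theorems
on closed and parabolic surfaces.
The work closest to ours is that of Sagman and Thalmaier~\cite{ST},
who admit infinite total curvature in genus zero.
When the curvature is infinite at several ends,
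they need an additional technical condition.

The purpose of this paper is to characterise finite index,
in every codimension, for parabolic surfaces of finite genus.
Neither the curvature nor the number of ends is restricted.
Along the way we prove Micallef's genus zero theorem
for all parabolic surfaces.

Our starting point is the method used by Carron, Exner
and Krej\v{c}i\v{r}\'{\i}k~\cite{CEK} to find bound states in quantum layers.
They regard a surface of finite total curvature as a punctured closed surface,
by Huber's theorem~\cite{Hu}.
Since the Dirichlet integral is conformally invariant,
they obtain mollifiers of arbitrarily small energy,
and these allow them to use trial functions that do not vanish at infinity.
When the energy of such a function is exactly zero,
they lower it by a compactly supported deformation.

In our problem the potential is not integrable,
so this method cannot be applied to the Jacobi operator as it stands.
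We apply it instead to a version of the second variation,
due to Ejiri and Micallef~\cite{EM},
which is defined on all vector fields and contains no derivative of the Gauss map.
That form is dominated by the Dirichlet integral,
so the mollifiers carry it over to the closed surface
across the essential singularities of the Gauss map.
By duality, finite index produces square integrable meromorphic
differentials that annihilate the Gauss map.
The same mollifiers show that these differentials are algebraic,
and this is the source of our results.

\section{Statement of Results}
Throughout, $\Sigma$~is a connected Riemann surface with local
coordinates $z=x+iy$.
A \emph{minimal surface} is a non-constant conformal harmonic map
$X:\Sigma\to\Real^n$.
Branch points are allowed unless we speak of an immersion.
Its \emph{index}, $\ind X$, is the supremum of the dimensions
of spaces of compactly supported normal fields on which
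the second variation of area is negative definite.
It is \emph{stable} if $\ind X=0$.

We write $a\cdot b$ for the complex bilinear product on~$\Com^n$
and $\langle a,b\rangle:=a\cdot\bar b$ for the Hermitian one.
For a subspace or subbundle~$F$, the corresponding orthogonal spaces
are denoted by~$F^\circ$ and~$F^\perp$,
and $P_F$ is the Hermitian projection onto~$F$.
We call~$F$ \emph{isotropic} if $F\subset F^\circ$.
The vector~$X_z$ spans an isotropic holomorphic line bundle
$T\subset\Sigma\times\Com^n$, the Gauss map of~$X$,
which extends across the branch points.
Let $\Lambda\subset\Com^n$ be the span of all the fibres of~$T$.
We say that~$X$ is \emph{holomorphic} if~$\Lambda$ is isotropic.
Equivalently, $X$~lies in an even-dimensional affine subspace
and is holomorphic for a constant orthogonal complex structure on it.

Our basic assumptions concern only the conformal type of~$\Sigma$.
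\begin{Assumption}{\Hi}
$\Sigma$ has finite genus.
\end{Assumption}
\begin{Assumption}{\Hii}
$\Sigma$ is parabolic, \emph{i.e.}, its positive superharmonic functions are constant.
\end{Assumption}
Under~$\Hi$, the surface~$\Sigma$ is conformally a domain
in a closed Riemann surface~$\hS$ of the same genus~\cite{Bo}.
We fix such an embedding and put $E:=\hS\setminus\Sigma$.
Then~$\Hii$ says that~$E$ is polar;
for instance, $E$~may be any compact countable set.

Let~$\mathcal W$ be the set of meromorphic maps $w:\hS\to\Com^n$
such that $w\cdot X_z=0$ on~$\Sigma$.
It is a vector space over the field of meromorphic functions on~$\hS$,
so it spans a holomorphic subbundle of $\hS\times\Com^n$.
We write this subbundle as~$H^\circ$ and call~$H$ the \emph{hull} of~$X$.
Thus~$H$ is the smallest holomorphic subbundle of $\hS\times\Com^n$
that contains~$T$ over~$\Sigma$.
It has rank one exactly when the Gauss map extends holomorphically to~$\hS$.

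A holomorphic subbundle~$F$ of the trivial bundle is called \emph{horizontal} if
\begin{equation}\label{horizontal}
  \xi\cdot\eta=0
  \qquad\textrm{and}\qquad
  \xi_z\cdot\eta=0
\end{equation}
for all local smooth sections $\xi,\eta$ of~$F$.
This is the condition in the twistor construction
of minimal surfaces in spheres~\cite{Ca,Br}.
Isotropic holomorphic line bundles are horizontal,
and so are constant isotropic subspaces.
To a horizontal~$F$ we attach the conformally invariant Hermitian form
\begin{equation}\label{form}
  Q_F[V]:=\int\big(|V_\bz|^2-|P_FV_\bz|^2-|P_{\bar F}V_z|^2\big)\,dx\,dy
\end{equation}
on smooth compactly supported $\Com^n$-valued functions.
If~$F$ is defined over~$\hS$, we denote by $\ind F$
the index of~$Q_F$ on $C^\infty(\hS;\Com^n)$.
We shall see that it is the index of an elliptic form
on a bundle of rank $n-2\,\mathrm{rank}\,F$; in particular, it is finite.

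\begin{Theorem}\label{thm.main}
Let $X:\Sigma\to\Real^n$ be a minimal surface satisfying~$\Hi$ and~$\Hii$,
and let~$H$ be its hull.
\begin{itemize}
\item[\emph{(i)}]
The following conditions are equivalent:
\begin{itemize}
\item[\emph{(a)}] $X$ has finite index;
\item[\emph{(b)}] $H$ is horizontal;
\item[\emph{(c)}] $T$ lies in some horizontal subbundle of $\hS\times\Com^n$.
\end{itemize}
\item[\emph{(ii)}]
If they hold, then $\ind X=\ind H$.
\item[\emph{(iii)}]
If~$\Sigma$ has genus zero, then the restriction of the bilinear product
to~$\Lambda$ has rank at most $3\ind X$.
\end{itemize}
\end{Theorem}

Let us relate this to the earlier work.
The two familiar sources of finite index, namely finite total curvature
and holomorphicity, are the two extreme cases of~(c):
a line bundle and a constant bundle.
Part~(i) identifies all the intermediate cases.
For $n=3$, part~(ii) is the known fact that the index can be computed
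from the extended Gauss map~\cite{FC,MR}.
In general it says that the transcendental part of the Gauss map
does not affect the index.
Completeness is not assumed.

If~$X$ is stable, part~(iii) says that~$\Lambda$ is isotropic.
This removes the finite total curvature from~\cite[Theorem~IV]{Mi}
and the condition on the ends from~\cite{ST}.
\begin{Corollary}\label{cor.stable}
Every stable parabolic minimal surface of genus zero in~$\Real^n$ is holomorphic.
\end{Corollary}

In codimension two there are no intermediate cases.
\begin{Corollary}\label{cor.four}
A minimal surface of finite index in~$\Real^4$ satisfying~$\Hi$ and~$\Hii$
is holomorphic or has finite total curvature.
\end{Corollary}
\noindent
To see this, note that the isotropic bundle~$H$ has rank one or two.
If the rank is one, the Gauss map extends to~$\hS$
and the total curvature is $-2\pi$ times its degree.
If the rank is two, then $H=H^\circ$, so by~\eqref{horizontal}
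the sections of~$H$ are preserved by~$\partial_z$ as well as by~$\partial_\bz$.
Hence~$H$ is constant.

The next example shows that Corollary~\ref{cor.four} fails in~$\Real^5$.
\begin{Example}\label{ex.Veronese}
Choose a unitary basis $\varepsilon_0,\dots,\varepsilon_4$ of~$\Com^5$
with $\varepsilon_j\cdot\varepsilon_k=(-1)^j\delta_{j+k,4}$,
and put $\nu(z):=\sum_j\binom{4}{j}^{1/2}z^j\varepsilon_j$.
Then $\nu(z)\cdot\nu(w)=(z-w)^4$, so $\nu$ and~$\nu'$ span a horizontal
bundle~$H$ over the Riemann sphere. Define
$$
  X:=\mathop{\mathrm{Re}}\int\big(e^z\nu+\nu'\big)\,dz
  \qquad\textrm{on}\quad\Com.
$$
Since $|e^z\nu+\nu'|\geq|\nu\wedge\nu'|/|\nu|=2(1+|z|^2)$,
this is a complete minimal immersion.
As~$e^z$ is not rational, its hull is~$H$ and $\Lambda=\Com^5$.
So~$X$ is not holomorphic, and its total curvature is infinite by~\cite{CO}.
The real unit vector orthogonal to~$H$ is the Veronese map $S^2\to S^4$.
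By formula~\eqref{odd} below, $\ind H$ is therefore the number of negative
eigenvalues of $-\Delta-6$ on the unit sphere.
Hence $\ind X=4$.
\end{Example}
\begin{Example}
Let $\mu(z):=(1-z^2,\,i(1+z^2),\,2z)$ and define $X:\Com\to\Real^{3m}$ by
$X_z=(\mu,e^z\mu,\dots,e^{(m-1)z}\mu)$.
The hull is the direct sum of~$m$ copies of the Gauss map of Enneper's surface,
each of index one.
Thus $\ind X=m$ and $\Lambda=\Com^{3m}$,
so part~(iii) is sharp for every value of the index.
\end{Example}

In~$\Real^4$, parabolicity can itself be deduced from finiteness of the index.
This gives a counterpart of the theorem of Fischer-Colbrie and Gulliver
that covers, in particular, all oriented surfaces of finite topology.
\begin{Theorem}\label{thm.four}
Let $X:\Sigma\to\Real^4$ be a complete minimal immersion,
where~$\Sigma$ has finite genus and at most countably many ends.
Then~$X$ has finite index if and only if it is holomorphic
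or has finite total curvature.
\end{Theorem}

\section{Preliminaries}
We omit $dx\,dy$ from the integrals and write~$\|\cdot\|$
for the $L^2$~norm of one-forms, which is conformally invariant.

\subsection{The second variation}
For compactly supported~$V$, Stokes' theorem gives
$\|V_z\|^2=\|V_\bz\|^2=\frac14\|dV\|^2$.
Hence $Q_F[\bar V]=Q_F[V]$.
The sesquilinear form corresponding to~\eqref{form} is
\begin{equation}\label{sesqui}
  Q_F(V,U)=\int\big\langle(1-P_F)V_\bz,U_\bz\big\rangle
  -\big\langle P_{\bar F}V_z,U_z\big\rangle.
\end{equation}
If~$F$ is isotropic, there is an orthogonal decomposition
$\Com^n=F\oplus\bar F\oplus N_F$,
where~$N_F$ is the complexification of a real bundle.

\begin{Lemma}\label{lem.radical}
Let~$F$ be horizontal.
Then compactly supported sections of~$F$ and of~$\bar F$
lie in the radical of~$Q_F$.
If~$F$ is defined over~$\hS$, then $\ind F<\infty$.
\end{Lemma}
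\begin{proof}
Let~$\xi$ be a section of~$F$.
We have $(1-P_F)\xi_\bz=0$ because~$F$ is holomorphic,
and $P_{\bar F}\xi_z=0$ by~\eqref{horizontal}.
So $Q_F(\xi,\cdot)=0$ by~\eqref{sesqui}.
The claim for~$\bar F$ follows by conjugation.

Consequently, the index of~$Q_F$ can be computed on sections~$s$ of~$N_F$.
For these, $P_Fs_\bz=-(P_F)_\bz\,s$ and $P_{\bar F}s_z=-(P_{\bar F})_z\,s$.
With any smooth metric on~$\hS$ we thus have
$Q_F[s]\geq\frac14\|ds\|^2-C\|s\|_{L^2}^2$,
and Rellich's theorem shows that the index is finite.
\end{proof}

The bundle~$N_T$ is the complexified normal bundle of~$X$.
If~$s$ is a real normal field, then $\langle s_z,X_z\rangle=-s\cdot X_{z\bz}=0$,
so the tangential part of~$s_z$ is $P_{\bar T}s_z$. It follows that
$$
  4\,Q_T[s]=\int|ds|^2-2\,|(ds)^{\mathrm{tan}}|^2
  =\int|\nabla^\perp s|^2-|(ds)^{\mathrm{tan}}|^2,
$$
which is the second variation of area.
By Lemma~\ref{lem.radical} and the invariance of~$Q_T$ under conjugation,
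$\ind X$ is the complex index of~$Q_T$ on the whole of $C_0^\infty(\Sigma;\Com^n)$.
This is the comparison between area and energy found in~\cite{EM};
on normal fields it is the complex stability formula of~\cite{Mi}.

If $n=2r+1$ and~$F$ is horizontal of rank~$r$,
then~$N_F$ is spanned by a real unit field~$\phi$.
Since~$F^\circ$ is holomorphic and contains~$\phi$,
and $\phi_\bz\cdot\phi=0$, we have $\phi_\bz\in F$. Therefore
\begin{equation}\label{odd}
  4\,Q_F[u\phi]=\int|du|^2-|d\phi|^2|u|^2.
\end{equation}

Suppose that $m:=\ind X$ is finite.
We fix an $m$-dimensional subspace of $C_0^\infty(\Sigma;\Com^n)$
on which~$Q_T$ is negative definite
and denote by~$\mathcal Z$ its $Q_T$-orthogonal complement.
Then~$\mathcal Z$ has codimension~$m$ and $Q_T\geq0$ on~$\mathcal Z$.

\subsection{Mollifiers}
Assumption~$\Hii$ is equivalent to the existence of functions
$\varphi_j\in C_0^\infty(\Sigma)$ with
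\begin{equation}\label{mollifiers}
  0\leq\varphi_j\leq1,\qquad
  \|d\varphi_j\|\to0,\qquad
  \varphi_j\to1\ \textrm{ locally uniformly on }\Sigma;
\end{equation}
see~\cite{Gr}.
These are the mollifiers of~\cite[Lemma~1]{CEK}.
We need the following consequences, of which the first two are classical.

\begin{Lemma}\label{lem.mollify}
Assume~$\Hi$ and~$\Hii$.
\begin{enumerate}
\item The set~$E$ has measure zero.
\item If $U\subset\hS$ is open, every square integrable holomorphic
one-form on $U\setminus E$ extends holomorphically to~$U$.
\item The index of~$Q_T$ on $C^\infty(\hS;\Com^n)$ equals $\ind X$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Extend~$\varphi_j$ by zero to~$\hS$.
By~\eqref{mollifiers} and the Poincar\'e inequality,
$\varphi_j\to1$ in $L^2(\hS)$.
As $\varphi_j=0$ on~$E$, this proves the first claim.

Let $w\,dz$ be a form as in the second claim
and let~$\zeta$ be a test function in a chart contained in~$U$. Then
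$\int w\varphi_j\zeta_\bz=-\int w\zeta(\varphi_j)_\bz\to0$.
Hence $\int w\zeta_\bz=0$, and Weyl's lemma applies.

Finally, the coefficients of~$Q_T$ are bounded and defined almost everywhere
on~$\hS$, so $|Q_T(V,V')|\leq C\|dV\|\,\|dV'\|$.
For $V\in C^\infty(\hS;\Com^n)$ we have $\|d(\varphi_jV-V)\|\to0$.
Thus, if~$Q_T$ is negative definite on a finite-dimensional space of such fields,
the form $V\mapsto Q_T[\varphi_jV]$ is negative definite on it for large~$j$.
\end{proof}

\subsection{Meromorphic differentials}
The next lemma turns an inequality into a meromorphic differential.
It is a version of the standard duality argument for~$\bar\partial$
and needs neither~$\Hi$ nor~$\Hii$.

Let $D_0,\dots,D_k$ be coordinate discs with disjoint compact closures in~$\Sigma$,
centred at points $p_0,\dots,p_k$.
Let $f_i\in C_0^\infty(D_i;\Com^N)$ and $a_i,b_i\in\Com^N$ be such that
the functionals $\ell_i(V):=\int_{D_i}f_i\cdot V$ satisfy
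\begin{equation}\label{jets}
  \ell_i(V)=a_i\cdot V(0)+b_i\cdot V'(0)
  \qquad\textrm{for all $V$ holomorphic in $D_i$}.
\end{equation}

\begin{Lemma}\label{lem.dual}
Let $F\subset\Sigma\times\Com^N$ be a holomorphic subbundle.
Suppose that
$$
  |\ell_i(V)|\leq C\,\|(1-P_F)V_\bz\|,\qquad i=0,\dots,k,
$$
for all~$V$ in a subspace $\mathcal Y\subset C_0^\infty(\Sigma;\Com^N)$
of codimension at most~$k$.
Then there are constants~$c_i$, not all zero,
and a meromorphic one-form~$\omega$ on~$\Sigma$ with values in~$F^\circ$,
which is square integrable outside the discs,
is holomorphic except at the points~$p_i$,
and has the principal part $c_i\,(a_i/z+b_i/z^2)\,dz$ at~$p_i$.
\end{Lemma}
\begin{proof}
By the Riesz theorem, there are square integrable forms $g_i\,d\bar z$
with values in~$F^\perp$ such that
$\ell_i(V)=\int\langle V_\bz,g_i\rangle$ on~$\mathcal Y$.
The differences of the two sides are $k+1$ functionals
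vanishing on~$\mathcal Y$, so they are linearly dependent.
We obtain constants~$c_i$, not all zero, such that $w:=\sum c_i\bar g_i$ satisfies
$$
  \sum c_i\,\ell_i(V)=\int w\cdot V_\bz
  \qquad\textrm{for all}\quad V\in C_0^\infty(\Sigma;\Com^N).
$$
The form $w\,dz$ is square integrable and takes values in~$F^\circ$.
It is holomorphic off the supports of the~$f_i$,
and $w_\bz=-c_if_i$ in~$D_i$.

In~$D_i$ put $u_i(z):=\int f_i(\zeta)\,(z-\zeta)^{-1}$,
so that $(u_i)_\bz=\pi f_i$ and $\pi w+c_iu_i$ is holomorphic.
Expanding $(z-\zeta)^{-1}$ in powers of~$\zeta$ and using~\eqref{jets},
we find $u_i=a_i/z+b_i/z^2$ near~$\partial D_i$.
Therefore the form
$$
  \omega:=\big({-\pi w}-c_iu_i+c_i\,(a_i/z+b_i/z^2)\big)\,dz
  \quad\textrm{in }D_i,
  \qquad
  \omega:=-\pi w\,dz\quad\textrm{elsewhere},
$$
is meromorphic and has the required poles.
It annihilates~$F$ outside the discs, hence everywhere by the identity theorem.
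\end{proof}

Below, $\varrho_i\in C_0^\infty(D_i)$ denotes a radial function of integral one.
Thus $\int\varrho_ih=h(0)$ for holomorphic~$h$.

\section{Parabolic Surfaces}
In this section we prove Theorem~\ref{thm.main}.
The implication (b)$\,\Rightarrow\,$(c) is trivial.
We obtain (c)$\,\Rightarrow\,$(a) and part~(ii) from two opposite bounds
on the index, and then derive (a)$\,\Rightarrow\,$(b) and part~(iii)
from Lemma~\ref{lem.dual}.

\subsection{Upper bound on the index}\label{sec.upper}
Let~$F$ be a horizontal bundle over~$\hS$ containing~$T$.
Then $P_F-P_T$ is the projection onto $F\cap T^\perp$, and~\eqref{form} gives
\begin{equation}\label{compare}
  Q_T[V]=Q_F[V]+\|(P_F-P_T)V_\bz\|^2+\|(P_F-P_T)(\bar V)_\bz\|^2
\end{equation}
for all $V\in C^\infty(\hS;\Com^n)$.
Hence $\ind X\leq\ind F$, which is finite by Lemma~\ref{lem.radical}.
\hfill\qed

\subsection{Lower bound on the index}
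Assume that~$H$ is horizontal.
We show that for $F=H$ the last two terms of~\eqref{compare}
can be made arbitrarily small without changing the first.

We claim that the forms $(P_H-P_T)\xi_\bz\,d\bar z$,
where~$\xi$ runs over the smooth sections of~$H$ on~$\hS$,
are dense among the square integrable $(0,1)$-forms
with values in $H\cap T^\perp$.
Let $g\,d\bar z$ be a form of the latter kind that is orthogonal to all of them.
Then $\lambda:=\langle\,\cdot\,,g\rangle\,dz$ is a square integrable
$(1,0)$-form on~$\hS$ with values in the dual bundle~$H^*$,
and $\int\langle\xi_\bz,g\rangle=0$ for every~$\xi$.
By Weyl's lemma, $\lambda$~is holomorphic on~$\hS$.
It vanishes on~$T$.
If it were not identically zero, its kernel would define a holomorphic
subbundle over~$\hS$ that contains~$T$ and has smaller rank than~$H$.
This contradicts the minimality of the hull, so $g=0$ and the claim follows.

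Let $V_1,\dots,V_k\in C^\infty(\hS;\Com^n)$ be a basis of a space
on which~$Q_H$ is negative definite, and let $\epsilon>0$.
Choose sections $\xi_j,\eta_j$ of~$H$ with
$$
  \|(P_H-P_T)(V_j+\xi_j)_\bz\|<\epsilon,
  \qquad
  \|(P_H-P_T)(\bar V_j+\eta_j)_\bz\|<\epsilon,
$$
and put $U_j:=V_j+\xi_j+\bar\eta_j$.
By~\eqref{horizontal}, $P_H$~annihilates $(\bar\xi_j)_\bz$ and $(\bar\eta_j)_\bz$,
and hence so does~$P_T$.
Now Lemma~\ref{lem.radical} and~\eqref{compare} give
$$
  Q_T\Big[\sum c_jU_j\Big]
  \leq Q_H\Big[\sum c_jV_j\Big]+2k\epsilon^2\sum|c_j|^2
  \qquad\textrm{for all}\quad c\in\Com^k.
$$
For small~$\epsilon$ the right-hand side is negative definite.
By Lemma~\ref{lem.mollify}, $\ind X\geq\ind H$.
Together with Section~\ref{sec.upper}, this shows that (b) implies
the equality in~(ii).
\hfill\qed

\subsection{Horizontality of the hull}\label{sec.hull}
Assume that $m:=\ind X$ is finite.
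Take any distinct points $p_0,\dots,p_m\in\Sigma$,
small coordinate discs~$D_i$ about them,
and nowhere vanishing holomorphic sections~$t_i$ of~$T$ over these discs. Put
$$
  \ell_i(V):=\int_{D_i}\varrho_i\,t_i\cdot V_z
  =-\int_{D_i}(\varrho_it_i)_z\cdot V.
$$
Then~\eqref{jets} holds with $a_i=0$ and $b_i=t_i(0)$.
Since $|t_i\cdot V_z|=|t_i|\,|P_{\bar T}V_z|$ and $Q_T\geq0$ on~$\mathcal Z$,
$$
  |\ell_i(V)|\leq C\,\|P_{\bar T}V_z\|\leq C\,\|(1-P_T)V_\bz\|
  \qquad\textrm{for}\quad V\in\mathcal Z.
$$
We apply Lemma~\ref{lem.dual} and extend the resulting form across~$E$
by Lemma~\ref{lem.mollify}.
This gives a meromorphic form~$\omega$ \emph{on the closed surface}~$\hS$,
holomorphic except at the~$p_i$, such that
\begin{equation}\label{omega}
  \omega\cdot X_z=0\ \textrm{ on }\Sigma,
  \qquad
  \omega=\Big(c_i\,\frac{t_i(0)}{z^2}+O(1)\Big)\,dz\ \textrm{ at }p_i,
\end{equation}
where not all the~$c_i$ vanish.
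By the definition of the hull, $\omega$~takes values in~$H^\circ$.

Call $p\in\Sigma$ \emph{good} if~$H^\circ$ has a holomorphic section~$w$
near~$p$ such that $w(p)$ spans~$T_p$ and $w_z(p)=0$.
If $c_i\neq0$, then~$p_i$ is good: we may take $w:=z^2\omega/dz$,
because~$\omega$ has no residue.
Thus any $m+1$ points include a good one,
so all points but at most~$m$ are good.

It follows by continuity that $T\subset H^\circ$ on~$\Sigma$.
By minimality of the hull, $H\subset H^\circ$.
Next, let~$\xi$ be a meromorphic section of~$H$ over~$\hS$,
and let~$p$ be a good point that is not a pole of~$\xi$.
Differentiating $\xi\cdot w=0$ at~$p$ gives $\xi_z(p)\cdot w(p)=0$.
So the meromorphic form~$d\xi$ satisfies $d\xi\cdot X_z=0$ on~$\Sigma$,
and therefore takes values in~$H^\circ$.
Meromorphic sections provide a frame of~$H$ off a finite set.
The Leibniz rule and the inclusion $H\subset H^\circ$ now give~\eqref{horizontal}
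for all smooth sections off that set, and hence everywhere by continuity.
This completes the proof of~(i) and~(ii).
\hfill\qed

\subsection{Genus zero}
We may assume that $m:=\ind X$ is finite.
Since~$X$ is harmonic and non-constant, $\Sigma$~is not compact,
so we may take $\Sigma\subset\Com$.
Let $p_0,\dots,p_m$ be distinct points at which $X_z\neq0$,
and choose $t_i:=X_z$ in Section~\ref{sec.hull}.
A meromorphic form on the sphere is determined by its principal parts,
so~\eqref{omega} becomes
$$
  \sum_{i=0}^m c_i\,\frac{X_z(p_i)\cdot X_z(z)}{(z-p_i)^2}=0
  \qquad\textrm{on}\quad\Sigma.
$$
Thus the functions $z\mapsto X_z(p)\cdot X_z(z)/(z-p)^2$, $p\in\Sigma$,
span a space~$\mathcal S$ of dimension at most~$m$.
The linear map $a\mapsto a\cdot X_z$ therefore sends~$\Lambda$ into
$\mathcal S+z\mathcal S+z^2\mathcal S$, which has dimension at most~$3m$.
Its kernel is $\Lambda\cap\Lambda^\circ$, and~(iii) follows.
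\hfill\qed

\section{Complete Surfaces in Four Dimensions}
We turn to Theorem~\ref{thm.four}.
Holomorphic curves are stable.
A complete minimal surface of finite total curvature is conformally
a finitely punctured closed surface, and its Gauss map extends
to the punctures~\cite{Hu,CO}; so it has finite index by Theorem~\ref{thm.main}.

For the converse, assume that $m:=\ind X$ is finite
and that~$X$ is not holomorphic.
By Corollary~\ref{cor.four}, it suffices to show that~$\Sigma$ is parabolic.

\subsection{An integrable differential}
We identify~$\Com^4$ with the $2\times2$ matrices,
that is, with $\Com^2\otimes\Com^2$, by the unitary map
$$
  a\ \longmapsto\ \frac1{\sqrt2}
  \begin{pmatrix}a_1+ia_2&-a_3+ia_4\\ a_3+ia_4&a_1-ia_2\end{pmatrix}.
$$
Writing $[u,u']:=\det(u,u')$, we have
$(u\otimes v)\cdot(u'\otimes v')=[u,u']\,[v,v']$.
The non-zero isotropic vectors are the tensors of rank one.
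Hence $T=A\otimes B$ for two holomorphic line subbundles~$A,B$
of $\Sigma\times\Com^2$.
Neither is constant, since otherwise~$\Lambda$ would be isotropic.
Let~$\alpha$ and~$\beta$ be local holomorphic frames of~$A$ and~$B$.

Put $\Pi:=P_B$ and let $e_1,e_2$ be the standard basis of~$\Com^2$.
For $v\in C_0^\infty(\Sigma;\Com^2)$ we use the trial fields
$$
  V_k:=v\otimes\Pi e_k,\qquad k=1,2.
$$
They generalise the projections of constant vectors used in~\cite{Mi}.
We write $u^\perp:=(1-P_A)u$.
Since~$B$ is holomorphic and $\Pi^2=\Pi$, we have
$\Pi_\bz=\Pi\,\Pi_\bz(1-\Pi)$.
Its adjoint~$\Pi_z$ maps~$B$ into~$B^\perp$ and annihilates~$B^\perp$.
It follows that
\begin{align}
  (1-P_T)(V_k)_\bz&=(v_\bz)^\perp\otimes\Pi e_k+v^\perp\otimes\Pi_\bz e_k
  \ \in\ A^\perp\otimes B,\label{first}\\
  (V_k)_z\cdot(\alpha\otimes\beta)&=[v,\alpha]\,[\Pi_ze_k,\beta].\label{second}
\end{align}
In particular, $|P_{\bar T}(V_k)_z|=|v^\perp|\,|\Pi_ze_k|$.
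When we sum the squared norms of~\eqref{first} over~$k$,
the cross term vanishes because $\Pi_\bz\Pi=0$.
Moreover, $\Pi_z$ and~$\Pi_\bz$ have the same Hilbert--Schmidt norm. Hence
\begin{equation}\label{trace}
  Q_T[V_1]+Q_T[V_2]=\|(v_\bz)^\perp\|^2.
\end{equation}

As in the critical case of~\cite{CEK}, we now pair these fields
with a compactly supported deformation.
Since~$A$ and~$B$ are not constant, the locally defined smooth function
$$
  h:=[\Pi_ze_1,\beta]\;\overline{[\alpha_z,\alpha]\,[e_1,\beta]}\;
  |\alpha|^{-2}|\beta|^{-2}
$$
has only isolated zeros.
Choose discs $D_0,\dots,D_{2m}$ with disjoint closures on which $h\neq0$,
and put $U_i:=-(\varrho_i/\bar h)\,\alpha\otimes e_1$, with~$\varrho_i$ real.
The field $(U_i)_\bz$ lies in $A\otimes\Com^2$,
so it is orthogonal to~\eqref{first}.
From~\eqref{sesqui} and~\eqref{second} we get
$$
  \ell_i(v):=Q_T(V_1,U_i)=\int_{D_i}\varrho_i\,[v,\alpha].
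$$
This functional satisfies~\eqref{jets} with $a_i\neq0$ and $b_i=0$.

Let~$\mathcal Y$ be the space of those~$v$ for which $V_1,V_2\in\mathcal Z$.
Its codimension is at most~$2m$.
For $v\in\mathcal Y$, we may replace~$U_i$ in $Q_T(V_1,U_i)$
by its $Q_T$-orthogonal projection onto~$\mathcal Z$.
The Schwarz inequality on~$\mathcal Z$ and~\eqref{trace} then give
$$
  |\ell_i(v)|^2\leq C\,Q_T[V_1]\leq C\,\|(v_\bz)^\perp\|^2.
$$
Lemma~\ref{lem.dual} yields a non-zero meromorphic form with values in~$A^\circ$,
which has finitely many poles and is square integrable outside a compact set.
Applying the map $(u_1,u_2)\mapsto(-u_2,u_1)$, we obtain such a form~$\omega_A$
with values in~$A$.
Exchanging the two factors gives such a form~$\omega_B$ with values in~$B$.

As~$X$ is an immersion, $X_z\,dz$ is a nowhere vanishing form
with values in $A\otimes B$.
So $\omega_A\otimes\omega_B=\theta\,X_z\,dz$,
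where~$\theta$ is a non-zero scalar meromorphic one-form on~$\Sigma$
with finitely many poles.
By the Schwarz inequality, there is a compact set $K\subset\Sigma$,
containing the poles in its non-empty interior, such that
\begin{equation}\label{integrable}
  \int_{\Sigma\setminus K}|\theta|\,|X_z|<\infty.
\end{equation}

\subsection{The conformal type}
By completeness, there are $\chi_j\in C_0^\infty(\Sigma)$, $0\leq\chi_j\leq1$,
whose gradients are uniformly bounded in the induced metric,
and which equal one on any given compact set for large~$j$.
We may assume that they all equal one on~$K$.
In coordinates, $|d\chi_j|\leq C|X_z|$, so~\eqref{integrable} implies
\begin{equation}\label{small}
  \int_\Sigma|\theta|\,|d\chi_j|\ \longrightarrow\ 0.
\end{equation}

Smooth $(1,0)$-forms~$u$ on~$\hS$ that vanish on~$K$ satisfy
$\|u\|_{L^1}\leq C\|\bar\partial u\|_{L^1}$.
Indeed, the Green operator of~$\bar\partial$ has a kernel of order
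$1/\mathrm{dist}$ and so is bounded on~$L^1$,
while the holomorphic forms make up a finite-dimensional space
and are determined by their values on~$K$.
By~\eqref{small}, the sequence $(\chi_j-\chi_1)\theta$
therefore converges in $L^1(\hS)$.
Thus, away from the poles, $\chi_j\theta$ converges locally in~$L^1$
to the extension of~$\theta$ by zero,
and $\bar\partial(\chi_j\theta)\to0$.
By Weyl's lemma, this extension agrees almost everywhere
with a meromorphic form on~$\hS$, which we again denote by~$\theta$.
It has only finitely many zeros, so~$E$ has measure zero.

Suppose that~$E$ contains a continuum with more than one point.
Then it contains such a continuum inside a coordinate square~$S$
on which~$|\theta|$ is bounded below by a positive constant.
By~\eqref{small}, $\int_S|d\chi_j|\to0$.
The projection of the continuum to one of the axes, say the horizontal one,
contains an interval~$J$.
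For almost every $x\in J$, the vertical segment of~$S$ over~$x$
contains both a point of~$E$, where $\chi_j=0$,
and a point of~$\Sigma$, where $\chi_j\to1$.
Fatou's lemma gives $\liminf\int_S|d\chi_j|\geq|J|>0$, a contradiction.

Hence~$E$ is totally disconnected,
and its points correspond to the ends of~$\Sigma$.
By assumption, $E$~is then countable, and therefore polar.
So~$\Hii$ holds, and Corollary~\ref{cor.four} completes the proof.
\hfill\qed

\section{Concluding Remarks}
Theorem~\ref{thm.main} describes all parabolic minimal surfaces
of finite genus and finite index.
One chooses a horizontal bundle over a closed surface,
removes a compact polar set, and integrates any non-zero holomorphic one-form
with values in the bundle and with purely imaginary periods.
The index is then determined by algebraic data,
whatever the singularities of the form may be.

Our results do not cover surfaces of infinite genus,
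for which the hull is not defined.
For a non-parabolic domain in a closed surface,
the argument of Section~\ref{sec.upper} still shows that~(c) implies finite index,
but the differentials of Lemma~\ref{lem.dual} need not extend,
and we make no claim about the converse.

In~$\Real^4$ we expect Theorem~\ref{thm.four} to hold
with no topological assumption, but we have not proved this.
The countability of the ends was used only in the last paragraph of the proof.
A counterexample of finite genus would therefore have to be
the complement in a closed surface of a totally disconnected set
of zero area and positive capacity.

\end{document}
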